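\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathbf g}
\newcommand{\m}{\mathbf m}
\newcommand{\gb}{\bar{\mathbf g}}
\newcommand{\go}{\mathring{\mathbf g}}
\newcommand{\LL}{\mathbf L}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RRR}{\mathbb R}
\newcommand{\SSS}{\mathbb S^2}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\chih}{\hat\chi}

\begin{document}
\title[Trapped surfaces from small critical data]{On the formation of trapped surfaces from small vacuum data of critical regularity}
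\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We study solutions of the Einstein vacuum equations in $3+1$ dimensions whose initial data $(\RRR^3,g,k)$ are close to the flat data $(\RRR^3,e,0)$ in the scale invariant norm
\begin{equation}\label{crit}
\|g-e\|_{\dot H^{3/2}}+\|k\|_{\dot H^{1/2}}.
\end{equation}
We prove that smallness of this norm does not prevent gravitational collapse. There are smooth, asymptotically flat data, with both \eqref{crit} and $\|g-e\|_{L^\infty}$ arbitrarily small, whose maximal development contains a closed trapped surface. Such a development is future geodesically incomplete.

The question belongs to the program of controlling vacuum space-times by the weakest possible norms. Klainerman and Rodnianski \cite{KR1} bounded the radius of injectivity of past null cones, and the null lapse along them, in terms of the $L^2$ norm of the curvature and the deformation tensor of a time foliation. This led to their breakdown criterion \cite{KR2} and was followed by the bounded $L^2$ curvature theorem \cite{KRS}, which is half a derivative above \eqref{crit}. The end point of the program is Klainerman's conjecture on the \emph{strong stability of Minkowski space} \cite{K}. It asks for a scale invariant smallness condition, involving $3/2$ derivatives of $g$ and $1/2$ derivatives of $k$ in $L^2$, which forces the future development to be complete. See \cite{S} for its recent status and \cite[Section 1.2]{KRS} for doubts about well-posedness at this level. Our theorem shows that the conjecture is false for the Sobolev norm \eqref{crit}, even when it is supplemented by the uniform norm of $g-e$.

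Several results pointed in the opposite direction. For the spherically symmetric Einstein-scalar field system, stability holds under scale invariant smallness conditions, of bounded variation type by Christodoulou \cite{C1} and of Sobolev type by Shen and Wan \cite{SW}. Without symmetry, Shen \cite{S} extended the theorem of Christodoulou and Klainerman \cite{CK} to the scale invariant rate of decay, for more regular data. Luk and Moschidis \cite{LM} proved that data close to Minkowskian ones in $B^{3/2}_{2,1}$ contain no trapped surface. The collapsing data of Christodoulou \cite{C3} and of An and Luk \cite{AL} can be made small in $H^s$ for $s<3/2$, but they are large in the norm \eqref{crit}.

Our proof rests on a blue-shift. Let $\mu_p$ be the square of the factor by which light is blue-shifted between the initial slice and a point $p$. It is a function on the celestial sphere of $p$. A short wave which converges to $p$, and has a prescribed shape near $p$, adds only $O(1/\min\mu_p)$ to the square of the critical norm. We call this increase the cost of the wave. It is therefore enough to make $\mu_p$ large in all directions at a small cost. We do so by inserting weak waves at smaller and smaller scales, using two effects.

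The first effect is linear. A wave of amplitude $\ep$ which is present at $p$ moves the density $\mu_p\,d\om$ along a vectorfield of size $\ep$ on the sphere, and every gradient field arises in this way. The cost is $O(\ep^2)$, so $1/\ep$ such waves at separated scales produce a finite displacement at cost $O(\ep)$. It follows that $\mu_p\,d\om$ can be rearranged at will, for free, as long as its total mass is unchanged.

The second effect is quadratic. By the Raychaudhuri equation, the mass carried by a bundle of rays grows with the integral of $s|\chih|^2$ along them, where $\chih$ is the shear and $s$ the affine parameter. In \cite{KR1} the integral of $|\chih|^2$ is controlled by the flux of curvature. The critical norm does not control it. A weak wave at a distance of $s_0$ wavelengths from $p$ acts as a lens, and multiplies the mass in a small disc by $1+cs_0\ep^2$, at a cost which is independent of $s_0$. We first move half of the mass into that disc. The total mass then grows at a rate which is arbitrarily large compared with the cost.

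These ideas are carried out in Section 3. They rely on a gluing theorem, proved in Section 5, which inserts an arbitrary incoming wave along a regular null cone.

The general plan of building a large deformation from many scales, and then sending a high frequency perturbation through it, is that of Bourgain and Li \cite{BL} for the Euler equations. Blue-shift along a past null cone is also the source of the instability of naked singularities in \cite{C2}. The linear effect is a form of the classical formula for the Doppler shift due to a gravitational wave \cite{EW}, see also \cite{KN}. The rearrangement uses Moser's argument \cite{Mo}. Our approximate solutions are in the tradition of \cite{CB,T}, we solve the constraints with the conic operators of Mao and Tao \cite{MT}, and the trapped surface itself is supplied by \cite{AL}.

\section{Main results}

We write initial data on $\Sigma=\RRR^3$ as $u=(g-e,k)$. The constraint equations are
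\[
\CC(u):=\big(R(g)-|k|^2+(\tr k)^2,\ \dv k-d\tr k\big)=0 .
\]
Let $W^{s,4}_{-\beta}$ be the usual weighted Sobolev space with decay rate $|x|^{-\beta}$. Its norm is the $\ell^4$ norm of the sequence $2^{j\beta}\|(\chi_jf)(2^j\cdot)\|_{W^{s,4}}$, $j\ge0$, for a dyadic partition of unity $\chi_j$. We set
\[
\|u\|_s=\|g-e\|_{W^{s,4}_{-3/4}}+\|k\|_{W^{s-1,4}_{-7/4}},\qquad
\|u\|_{cr}^2=\|g-e\|^2_{\dot H^{3/2}}+\|k\|^2_{\dot H^{1/2}} .
\]
Then $\|g-e\|_{L^\infty}\les\|u\|_1$ and $\|u\|_{cr}\les\|u\|_2$. A \emph{data set} is a solution of the constraints with $\|u\|_s<\infty$ for every $s$. It is smooth and asymptotically flat. Its \emph{development} is its maximal globally hyperbolic vacuum development. We use the standard facts on developments, including Cauchy stability, as found in \cite{HE,R}.

\subsection{Regular observers}
An \emph{observer} is a point $p$ in the future of $\Sigma$ together with an orthonormal frame $(T,e_1,e_2,e_3)$ at $p$, with $T$ future directed. For $\om\in\SSS$ let $\gamma_\om(s)$ be the past null geodesic from $p$ with initial velocity $-T+\om^ie_i$.

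\begin{definition}
The observer $p$ is \emph{regular} if $(s,\om)\mapsto\gamma_\om(s)$ is an embedding for $s>0$, up to and including the points where the geodesics meet $\Sigma$. These points form a sphere $S_p\subset\Sigma$. With $\mathbf n$ the unit normal of $\Sigma$, we set
\[
\mu_p(\om)=\g(\dot\gamma_\om,\mathbf n)^{-2}\big|_{S_p}.
\]
\end{definition}

Thus $p$ is regular when its null radius of injectivity, in the sense of \cite{KR1}, reaches beyond $\Sigma$. We call a surface \emph{$\eta$-round} if it is a radial graph over the unit sphere whose radius function is at $C^1$ distance less than $\eta$ from $1$.

\begin{theorem}[Main Theorem I]\label{main1}
For all $\eta,M>0$ there is a data set with $\|u\|_{cr}+\|u\|_1<\eta$ whose development contains a regular observer $p$ such that $S_p$ is $\eta$-round and $\mu_p\ge M$ on all of $\SSS$.
\end{theorem}

\begin{theorem}[Main Theorem II]\label{main2}
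For every $\eta>0$ there is a data set on $\RRR^3$ with
\[
\|g-e\|_{\dot H^{3/2}}+\|k\|_{\dot H^{1/2}}+\|g-e\|_{L^\infty}<\eta
\]
whose development contains a closed trapped surface in the future of $\Sigma$. In particular the development is future null geodesically incomplete.
\end{theorem}

\noindent{\bf Remark 1.} The three norms are invariant under dilations. The collapse can therefore be made to occur in an arbitrarily small region and after an arbitrarily short time.

\medskip
\noindent{\bf Remark 2.} The conjecture in \cite{K} leaves the precise smallness condition open. We rule out the Sobolev norm, and with it every weaker norm. We prove nothing about the stronger scale invariant norm $\dot B^{3/2}_{2,1}\times\dot B^{1/2}_{2,1}$, in which our rearrangements are no longer free, nor about $H^s$ with $s>3/2$.

\subsection{Incoming waves}
In Minkowski space $(\RRR^{1+3},\m)$ let $r=|x|$, $\vt=x/r$ and $v=t+r$. A \emph{profile} is a smooth field $F(v,\vt)$ of symmetric trace-free tensors tangent to $\SSS$, compactly supported in $v>0$. A prime denotes $\pr_v$. We regard $F(v,\vt)$ also as a $3\times3$ matrix which annihilates $\vt$. Fix $V$ such that $F$ is supported in $v<V-1$.

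We say that a tensor, defined for $|v|\le V+3$ and $r$ large, belongs to $S^j$ if it vanishes for $v\le0$ and its components $f$ in the coordinates $(t,x)$ satisfy
\begin{equation}\label{Sj}
|\pr_v^a(r\pr_r)^b\pr_\vt^cf|\les r^{-j}\qquad\text{for all }a,b,c .
\end{equation}
Here $\pr_v,\pr_r,\pr_\vt$ refer to the coordinates $(v,r,\vt)$. When there is an amplitude parameter $\ep$, the same bounds are required for all derivatives in $\ep$.

\begin{theorem}\label{scat}
Given $F$ and $V$, there are $R>1$ and a smooth family of vacuum metrics $\g_\ep$, $|\ep|\le1$, on $\{t\le-R,\ v\le V+3\}$ such that $\g_0=\m$, $\g_\ep=\m$ for $v\le0$, and
\[
\g_\ep-\m-\ep F(v,\vt)/r\in S^2 .
\]
\end{theorem}

For $R'\ge R$ we denote by $B_{R'}$ the ball $\{t=-R',\ v+|t|^{-1/2}\le V\}$. When $\ep$ is small, smooth dependence on the data on $B_R$ allows us to continue $\g_\ep$, smoothly in $\ep$, to the whole region $\{v\le V-1\}$.

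We next describe null geodesics at large $r$. Suppose that in the coordinates $(v,r,\vt^A)$ an inverse metric satisfies
\begin{equation}\label{inv}
\g^{vr}-1,\ \g^{vv},\ \g^{vA},\ \g^{AB}=O(r^{-2}),\qquad \g^{rr},\ \g^{rA}=O(1),
\end{equation}
and that the same bounds hold for derivatives in $v,\vt,\ep$. This is the case for $\g_\ep$. Let $\xi$ be the covector of a past null geodesic, with $\xi_v$ comparable to $1$ and $\xi_A$ bounded. The null condition can be solved in the form $\xi_r=-\mathcal H(r;v,\vt,\xi_v,\xi_A)$, where $\mathcal H=O(r^{-2})$ together with its derivatives in the last four variables. Parametrized by $r$, the geodesics form the Hamiltonian flow of $\mathcal H$. Hence
\begin{equation}\label{ham}
\frac{d}{dr}(v,\vt,\xi_v,\xi_A)=O(r^{-2}),\qquad \frac{dr}{ds}=\xi_v+O(r^{-2}),
\end{equation}
and these bounds persist after differentiation in $\ep$ and in the initial conditions.

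Now let $q=(t_q,x_q)$ satisfy $|t_q|+|x_q|<V-2$. Equip $q$ with a $\g_\ep$-orthonormal frame which is smooth in $\ep$ and is the standard frame for $\ep=0$. By \eqref{ham}, for small $\ep$ the limits
\begin{equation}\label{laphi}
\la(\om)=\lim_{s\to\infty}\xi_v,\qquad \phi(\om)=\lim_{s\to\infty}\vt
\end{equation}
exist along $\gamma_\om$ and are smooth in $(\ep,\om)$. For $\ep=0$ we have $\la=1$ and $\phi=\mathrm{id}$. We always take $\ep$ so small, depending only on $F,V,q$ and the frame, that the past cone of $q$ is embedded and that $\om\mapsto\vt$ is a diffeomorphism for every large $r$, including $r=\infty$.

\subsection{The insertion theorem}
The next theorem glues $\g_\ep$, at a small scale $\de$, onto the past cone of a regular observer.

\begin{theorem}\label{insert}
There is an absolute constant $\eta_0>0$ with the following property. Let $u$ be a data set with $\|u\|_1<\eta_0$, and let $p$ be a regular observer such that $S_p$ is $\eta_0$-round. Let $F,V$ be as above and $|\ep|\le1$. Then there are data sets $u_\de$ such that the following hold as $\de\to0$.
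\begin{enumerate}
\item[(i)] We have $\|u_\de-u\|_1\to0$ and
\[
\limsup\|u_\de\|_{cr}^2\le\|u\|_{cr}^2+\frac{C_F\,\ep^2}{\min\mu_p},
\]
where $C_F$ depends only on $F$.
\item[(ii)] For every large $R'$, the development of $u_\de$ contains a space-like ball in the future of $\Sigma$ whose induced data, dilated by $\de^{-1}$, converge in $C^{12}$ to the data induced by $\g_\ep$ on $B_{R'}$.
\item[(iii)] If $q$ and $\ep$ are as in \eqref{laphi}, the development of $u_\de$ contains a regular observer $p_\de$ such that $S_{p_\de}\to S_p$ in $C^1$ and
\[
\mu_{p_\de}\to\la^{-2}\,\mu_p\circ\phi\qquad\text{uniformly}.
\]
\end{enumerate}
\end{theorem}

It is essential that $C_F$, $\la$ and $\phi$ do not depend on $(u,p)$. The rate of convergence does. We take Theorems \ref{scat} and \ref{insert} for granted in the next two sections and prove them in Section 5.

\section{Proof of Main Theorem I}

For $c\ge0$ let $\RR(c)$ be the set of continuous functions $\mu>0$ on $\SSS$ with the following property. For every $\eta>0$ there are a data set $u$ and a regular observer $p$ such that
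\[
\|u\|_{cr}^2<c+\eta,\qquad\|u\|_1<\eta,\qquad S_p\text{ is }\eta\text{-round},\qquad\mu_p>(1-\eta)\mu .
\]
We must show that $\RR(0)$ contains every positive constant.

The point $(1,0)$ of Minkowski space shows that $1\in\RR(0)$. If $\mu\in\RR(c)$, then so is every smaller positive continuous function. If $\mu_j\in\RR(c_j)$, $c_j\to c$ and $\mu_j\to\mu>0$ uniformly, then $\mu\in\RR(c)$. Finally, Theorem \ref{insert} gives
\begin{equation}\label{move}
\mu\in\RR(c)\quad\Longrightarrow\quad\la^{-2}\mu\circ\phi\in\RR\Big(c+\frac{C_F\,\ep^2}{\min\mu}\Big).
\end{equation}

\subsection{The geometry of the cone at infinity}
Let $\sigma$ be the round metric of $\SSS$, and let $\sigma_s$ be the metric induced by $\g_\ep$ on the section $\om\mapsto\gamma_\om(s)$ of the past cone of $q$. The induced metric does not change if we use a section of constant $r$ through the same point. By \eqref{ham} it follows that
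\begin{equation}\label{siginf}
s^{-2}\sigma_s\to\la^2\phi^*\sigma\qquad(s\to\infty),
\end{equation}
also after differentiation in $\ep$.

Let $\varrho^2d\om$ be the area element of $\sigma_s$ and $\chih$ the shear. In vacuum the Raychaudhuri equation reads $\pr_s^2\varrho=-\frac12|\chih|^2\varrho$, with $\varrho(0)=0$ and $\pr_s\varrho(0)=1$. Therefore
\begin{equation}\label{J}
J:=\la^2\det d\phi=\Big(1-\frac12\int_0^\infty|\chih|^2\varrho\,ds\Big)^2,
\end{equation}
and the expression in parentheses is positive. In particular $J\le1$. The total mass of the new density in \eqref{move} is
\begin{equation}\label{mass}
\int_{\SSS}\la^{-2}\mu\circ\phi\,d\om=\int_{\SSS}\frac{\mu}{J\circ\phi^{-1}}\,d\om .
\end{equation}

Let $W=\pr_\ep\mathrm{Riem}(\g_\ep)|_{\ep=0}$. Along $\gamma_\om$ put $\alpha=W(\,\cdot\,,\dot\gamma_\om,\,\cdot\,,\dot\gamma_\om)$, a trace-free tensor on $\om^\perp$. The Jacobi equation gives, at $\ep=0$,
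\begin{equation}\label{jac}
\pr_\ep(s^{-2}\sigma_s)=-2\int_0^ss'\Big(1-\frac{s'}s\Big)\alpha\,ds',\qquad
\Big(\pr_s+\frac2s\Big)\pr_\ep\chih=-\alpha .
\end{equation}

\begin{lemma}\label{lin}
The tensor $W$ is the linearized curvature of the transverse, trace-free wave
\[
h_{ij}(t,x)=\frac1{2\pi}\int_{\SSS}F'_{ij}(t+x\cdot n,n)\,dn,\qquad h_{0\beta}=0 .
\]
Moreover $h-F/r\in S^2$.
\end{lemma}

\begin{proof}
Let $\bar F(v,\vt,z)$ be the mean of $F(v,\cdot)$ over the circle $1-n\cdot\vt=z$. It is smooth up to $z=0$, where it equals $F$. For large $r$,
\[
h=\frac1r\int_0^\infty\bar F'(v-y,\vt,y/r)\,dy\in\frac{F(v,\vt)}r+S^2 .
\]
The difference of the two linearized curvatures thus belongs to $S^2$, and it vanishes for $v\le0$. Its components solve the flat wave equation in $\{v\le V-1\}$. Their energy on $\{t=-R'\}$ is $O(R'^{-2})$. Letting $R'\to\infty$ we see that they vanish.
\end{proof}

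\subsection{Rearranging the blue-shift}

\begin{lemma}\label{first}
Let $f$ be a finite sum of spherical harmonics. We can choose $F$, $q$ and the frame at $q$ so that, at $\ep=0$,
\[
\pr_\ep\phi=\nabla f,\qquad\pr_\ep\la=-\tfrac12\Delta f .
\]
\end{lemma}

\begin{proof}
Write $X=\pr_\ep\phi$ and $\dot\la=\pr_\ep\la$. By \eqref{siginf} and \eqref{jac}, the tensor $\mathcal L_X\sigma+2\dot\la\sigma$ is trace-free and depends only on $W$. Thus $\dot\la=-\frac12\dv X$. The metric $\m+\ep h$ of Lemma \ref{lin} satisfies \eqref{inv} and has the same $W$. Its field $X$ therefore differs from that of $\g_\ep$ by a conformal Killing field of $\SSS$.

Applying a Lorentz transformation of size $\ep$ to the frame at $q$ adds an arbitrary conformal Killing field to $X$. These fields include the gradients of the harmonics of degree one. So we may compute with $\m+\ep h$, and by linearity it suffices to treat a harmonic $Y$ of degree $\ell\ge2$.

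Take $q=(1,0)$, with the frame $\pr_t$, $\pr_i-\frac\ep2h_{ij}\pr_j+O(\ep^2)$. Take $F=\beta(v)\hat\nabla^2Y$, where $\hat\nabla^2$ is the trace-free Hessian and $\beta'(1)=1$. The geodesic equation for $\xi_v=\xi(\pr_t)$ gives
\[
\dot\la(\om)=\frac12\int_0^\infty\pr_th_{ij}(1-s,s\om)\om^i\om^j\,ds
=\frac1{4\pi}\int_{\SSS}\frac{(\hat\nabla^2Y)_{ij}(n)\,\om^i\om^j}{1-n\cdot\om}\,dn .
\]
The maps $Y\mapsto\dot\la$ and $Y\mapsto X$ commute with $O(3)$. By Schur's lemma $\dot\la$ is a multiple of $Y$ and $X$ is a multiple of $\nabla Y$; the rotated gradient is excluded by parity. To find the first multiple let $Y=P_\ell(n_3)$ and $\om=e_3$. Then
\[
\dot\la(e_3)=\frac14\int_{-1}^1P_\ell''(z)(1-z)(1+z)^2\,dz=P_\ell(1).
\]
Here we integrated by parts twice and used that $P_\ell$ is orthogonal to linear functions. Hence $\dot\la=Y$, and so $X=\frac2{\ell(\ell+1)}\nabla Y$.
\end{proof}

\begin{proposition}\label{free}
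If $\mu\in\RR(c)$ and $\tilde\mu$ is a positive continuous function with $\int\tilde\mu<\int\mu$, then $\tilde\mu\in\RR(c)$.
\end{proposition}

\begin{proof}
Let $f$ be as in Lemma \ref{first} and let $\Phi_t$ be the flow of $\nabla f$. Apply \eqref{move} $N$ times with $\ep=1/N$, using the same pair $(\la,\phi)$ each time. The result is
\[
\mu\circ\phi^N\prod_{j<N}(\la\circ\phi^j)^{-2}.
\]
As $N\to\infty$ it converges uniformly to
\[
\mu\circ\Phi_1\,\exp\int_0^1\Delta f\circ\Phi_t\,dt=\mu\circ\Phi_1\,\det d\Phi_1 .
\]
The intermediate functions are bounded below uniformly in $N$, so the total cost is $O(N\ep^2)\to0$. Thus $\RR(c)$ is invariant under the pull-back of densities by $\Phi_1$. The flow of any smooth time dependent gradient field is a $C^1$ limit of compositions of such maps, so $\RR(c)$ is invariant under these flows as well.

Now choose smooth positive functions $\mu_0\le\mu$ and $\mu_1\ge\tilde\mu$ with equal integrals. Put $\mu_t=(1-t)\mu_0+t\mu_1$ and solve $\dv(\mu_t\nabla f_t)=\mu_1-\mu_0$. The flow of $-\nabla f_t$ carries $\mu_0\,d\om$ to $\mu_1\,d\om$. Its inverse is again the flow of a time dependent gradient field. Hence $\mu_1\in\RR(c)$.
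\end{proof}

\subsection{Amplifying the blue-shift}

\begin{lemma}\label{lens}
There are a profile $F$ and a constant $c_1>0$ with the following property. For every $s_0\ge2$ one can choose $V$, $q$ and an open disc $D\subset\SSS$ so that, for all sufficiently small $\ep$,
\[
J\circ\phi^{-1}\le1-c_1s_0\ep^2\quad\text{on }D .
\]
\end{lemma}

\begin{proof}
Fix any $F\ne0$. The linearized curvature $W$ of the wave $h$ is a Weyl tensor which does not vanish identically, since its leading term at infinity is determined by $F''$. So there are a point $z$ and a null vector $L=(-1,\om_*)$ such that $W(\,\cdot\,,L,\,\cdot\,,L)\neq0$ on $\om_*^\perp$ at $z$. Let $q=z-s_0L$, and take $V$ large.

Along $\gamma_{\om_*}$ the tensor $\alpha$ is a fixed function of $s-s_0$, and it does not vanish at $s=s_0$. Test the second equation in \eqref{jac} against a fixed bump function of $s-s_0$ supported in $I=[s_0-1,s_0+1]$. This gives $\|\pr_\ep\chih\|_{L^2(I)}\ge c$, with $c>0$ independent of $s_0$. By continuity the same holds, with $c/2$, for $\om$ near $\om_*$.

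On $I$ we have $\varrho=s+O(\ep)$, $s\ge s_0/2$ and $\chih=\ep\,\pr_\ep\chih+O(\ep^2)$. The claim follows from \eqref{J}, since $\phi\to\mathrm{id}$ as $\ep\to0$.
\end{proof}

We can now finish the proof. Fix $s_0$, and let $D$ be given by Lemma \ref{lens}. Let $\mu_*$ be the sum of the constant $\frac12$ and a nonnegative continuous function of mean $\frac12$ supported in $D$. Fix $\ep\neq0$ so small that Lemma \ref{lens} applies and $\kappa:=\frac13c_1s_0\ep^2\le1$.

Suppose that $m\mu_*\in\RR(c)$ for some number $m>0$. By \eqref{move}, \eqref{mass} and the inequality $J\le1$, the set $\RR(c+2C_F\ep^2/m)$ contains a function whose mean is at least $m(1+\frac12c_1s_0\ep^2)$. By Proposition \ref{free},
\[
m(1+\kappa)\mu_*\in\RR\big(c+2C_F\ep^2/m\big).
\]
We can start with $m=\frac12$ and $c=0$, again by Proposition \ref{free}. For every $j$, the function $\frac12(1+\kappa)^j\mu_*$ then belongs to $\RR(c)$ with
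\[
c=4C_F\ep^2\sum_{i\ge0}(1+\kappa)^{-i}\le\frac{8C_F\ep^2}\kappa=\frac{24\,C_F}{c_1s_0}.
\]
Since $\mu_*\ge\frac12$, this set $\RR(c)$ contains every positive constant. Letting $s_0\to\infty$, the same is true of $\RR(0)$. \qed

\section{Proof of Main Theorem II}

We use the following consequence of the main theorem of An and Luk \cite{AL}. It corresponds to $a=B^2A^2$ and $b=b_0$ in their notation.

\begin{theorem}[An-Luk]\label{anluk}
For every $B\ge1$, all sufficiently large $A$, and all $d>0$ sufficiently small in terms of $A$ and $B$, the following holds. Consider smooth characteristic vacuum data consisting of the incoming Minkowski light cone from the unit sphere and an outgoing null hypersurface from the same sphere, with affine parameter $\underline u\in[0,d]$. Assume that the shear of the outgoing hypersurface satisfies
\[
\sum_{i\le7}\sup_{\underline u}\|\nabla^i\chih\|_{L^2(S_{\underline u})}\le BA,\qquad
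\inf_{\vt}\int_0^d|\chih|^2\,d\underline u\ge B^{-1}A^2d .
\]
Then the future development of these data contains a closed trapped surface.
\end{theorem}

Choose a profile $F_0$, supported in $0<v<1$, such that $\int|F_0'(v,\vt)|^2dv>0$ for every $\vt$. A finite sum of pieces with disjoint supports in $v$ will do. Let $F=AF_0$ and $V=3$, and consider the metric $\g_1$ of Theorem \ref{scat}.

Let $H$ be the outgoing null hypersurface from the sphere $\{v=0,\ r=R_1\}$, with $R_1$ large. We follow it up to the value $\underline u=\frac12$ of its affine parameter, normalized by the generator $\pr_t+\vt^i\pr_i$ on that sphere. The term $F/r$ annihilates $\pr_t+\vt^i\pr_i$. Hence $t-r$ solves the eikonal equation up to an error in $S^2$. Integrating along characteristics over a bounded range of $v$, we find that $H$ is a level set of an optical function in $t-r+S^2$. On $H$, therefore,
\[
v=2\underline u+O(R_1^{-2}),\qquad\chih=AF_0'/R_1+O(R_1^{-2}),
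\]
and the same holds after angular differentiation.

Dilate by $1/R_1$. For large $R_1$ the hypotheses of Theorem \ref{anluk} hold with $d=1/(2R_1)$ and a constant $B$ which depends only on $F_0$. We fix $A$, and then $R_1$, so that the theorem applies.

The solution it provides can be attached to the flat region $\{v\le0\}$ and to the past of $H$. This produces a globally hyperbolic development of the data on a ball contained in $B_{R'}$, for every large $R'$. Thus the maximal development of the data induced by $\g_1$ on $B_{R'}$ contains a closed trapped surface.

The profile $F$ is now fixed. Main Theorem I gives a data set $u$, as small as we wish, and a regular observer $p$ for which $C_F/\min\mu_p$ is as small as we wish. Apply Theorem \ref{insert} with $\ep=1$. By (i), the norms $\|u_\de\|_{cr}$ and $\|u_\de\|_1$ are as small as we wish once $\de$ is small. Being trapped is an open condition in the $C^1$ topology of the metric. By (ii) and Cauchy stability, the development of $u_\de$ therefore contains a closed trapped surface when $\de$ is small. Its Cauchy surface $\RRR^3$ is not compact, so Penrose's theorem \cite{HE} gives future null incompleteness. \qed

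\section{Insertion of a wave along a null cone}

It remains to prove Theorems \ref{scat} and \ref{insert}. We build an approximate solution of very high order in a thin strip outside the cone, and correct it by an energy estimate which may lose a fixed power of the distance to the vertex. In this section implicit constants may depend on $u,p,F,V$ and on the order of approximation, but not on $\de$.

\subsection{Coordinates}
Let $\go$ be the development of $u$, and let $\mathcal N$ be the part of the past cone of $p$ above $\Sigma$. Since $p$ is regular, $\mathcal N$ is the boundary of $J^-(p)$ in that region. In particular $J^-(p)$ is determined there by the data inside $S_p$.

Transport the frame at $p$ parallelly along the time-like geodesic with tangent $T$, and let $v$ be the proper time of this geodesic. We give the coordinates $(v,r,\vt)$ to the point $\gamma_\vt(r)$ on the past cone of the observer at time $v$. By regularity these are coordinates in a neighborhood of $\mathcal N\setminus\{p\}$. The vectorfield $\LL=\pr_r$ is the gradient of $v$ and is null and geodesic. Put $t=v-r$ and $x=r\vt$. The components of $\go-\m$ in the coordinates $(t,x)$ are smooth functions of $(v,r,\vt)$ up to $r=0$, where they vanish.

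Near $\mathcal N$ fix a time function $\tau$ which equals $t$ near $p$ and is constant on $\Sigma$. To construct it, first choose $\tau$ on $\mathcal N$ with $\pr_r\tau<0$, and then take $\pr_v\tau$ large wherever it is not prescribed.

A \emph{screen tensor} is a symmetric trace-free tensor on the spheres of constant $(v,\tau)$, extended by zero on their normal planes. Parallel transport in $\LL^\perp/\LL$ along the generators identifies screen tensors isometrically with tensors on $\SSS$. In this way we regard the profile $F$ as a screen tensor. Let $\varrho^2d\vt$ be the area element of the spheres. There are no conjugate points, so $\varrho/r$ is smooth and positive.

We now dilate by $\de^{-1}$, keeping the names $\go,v,r,\tau,\varrho$, and work in the strip $|v|\le V+3$. There $|\tau|\approx r\les\de^{-1}$. We define $S^j$ by \eqref{Sj}, uniformly in $\de$. The derivatives of order $j\ge0$ of $\go$ in the coordinates $(t,x)$ obey the bounds \eqref{Sj}, and the same is true for a null frame adapted to the spheres. Derivatives tangent to the level sets of $v$, in unit directions, map $S^j$ to $S^{j+1}$. As $\de\to0$ we have $\go\to\m$, $\tau\to t$ and $\varrho\to r$, locally smoothly. We refer to this limit as the \emph{flat case}. All statements below include it and concern large $r$.

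\subsection{Approximate solutions}

\begin{lemma}\label{formal}
For each $j\ge3$ there is a metric $\g^{(j)}\in\go+\ep F/\varrho+S^2$ such that
\[
\Ric(\g^{(j)})\in S^j,\qquad\g^{(j+1)}-\g^{(j)}\in S^{j-1}.
\]
It equals $\go$ for $\ep=0$. As $\de\to0$ it converges locally smoothly to the corresponding metric $\g^{(j)}_\flat$ of the flat case.
\end{lemma}

\begin{proof}
Write $dv\odot\zeta$ for the symmetrized product, and put $\bar h=h-\frac12(\tr h)\go$. Up to curvature terms, the linearization of the Ricci tensor at $\go$ is
\[
-\tfrac12\Box h_{\alpha\beta}+\nabla_{(\alpha}\nabla^\gamma\bar h_{\beta)\gamma}.
\]
Let $\g\in\go+\ep F/\varrho+S^2$ and $h\in S^j$, $j\ge2$. We need three facts.

(a) The only terms which do not gain a power of $r$ are linear in $h$ and contain two $v$-derivatives. Since $dv$ is null,
\[
\Ric(\g+h)-\Ric(\g)\in dv\odot\bar h''(\LL,\cdot)+S^{j+1}.
\]
The equation $\bar h''(\LL,\cdot)=\zeta$ can be solved by two integrations from $v=0$. So a correction in $S^j$ removes any error $dv\odot\zeta\in S^j$, modulo $S^{j+1}$.

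(b) If $h$ is a screen tensor, then for some $\zeta\in S^{j+1}$,
\[
\Ric(\g+h)-\Ric(\g)\in-\varrho^{-1}\pr_r(\varrho h')+dv\odot\zeta+S^{j+2}.
\]
Indeed $\tr h=0$ and $\nabla^\gamma h_{\beta\gamma}\in S^{j+1}$, so the divergence term contributes only to $\zeta$. Next,
\[
\Box h\in2\nabla_{\LL}h'+2\varrho^{-1}(\pr_r\varrho)h'+S^{j+2},
\]
and $\nabla_\LL h'$ differs from $\pr_rh'$ by a term $dv\odot\zeta$. It remains to consider the terms of order $S^{j+1}$ which are bilinear in $F/\varrho$ and $h$. They contain two $v$-derivatives, hence two factors $dv$. The contraction of $dv$ with itself, or with a screen tensor, is zero. These terms are therefore multiples of $dv\otimes dv$. The same computation gives $\Ric(\go+\ep F/\varrho)\in dv\odot S^2+S^3$.

(c) Suppose that $\Ric(\g)\in S^j$, and let $G$ be the Einstein tensor of $\g$. The Bianchi identity gives $G'(\LL,\cdot)\in S^{j+1}$. Integrating from $v=0$ we get $G(\LL,\cdot)\in S^{j+1}$. In a null frame this says that $\Ric(\LL,\LL)$, the components $\Ric(\LL,e_a)$, and the trace of $\Ric$ on the spheres belong to $S^{j+1}$. Hence
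\[
\Ric(\g)\in\hat R+dv\odot\zeta+S^{j+1},
\]
with $\hat R\in S^j$ a screen tensor and $\zeta\in S^j$.

We obtain $\g^{(3)}$ from $\go+\ep F/\varrho$ by (a). Given $\g^{(j)}$, let $\hat R$ be as in (c) and solve $\pr_r(\varrho h')=\varrho\hat R$. We integrate in $r$ from the outer end of the strip, which we place beyond $\Sigma$ at a distance comparable to $\de^{-1}$. In the flat case we integrate from infinity. We then integrate in $v$ from $v=0$. Since $j>2$, the result is a screen tensor $h\in S^{j-1}$. By (b), adding $h$ removes $\hat R$. A correction of type (a) then yields $\g^{(j+1)}$. The convergence as $\de\to0$ follows at each step by dominated convergence.
\end{proof}

\subsection{Energy estimates}
Let $\gb\in\go+\ep F/\varrho+S^2$. We look for a vacuum metric $\g=\gb+\psi$ in the gauge
\[
H^\gamma:=\g^{\alpha\beta}\big(\Gamma(\g)-\Gamma(\gb)\big)^\gamma_{\alpha\beta}=0 .
\]
In the coordinates $(t,x)$ the reduced equations have the form
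\begin{equation}\label{red}
\g^{\alpha\beta}\pr_\alpha\pr_\beta\psi=P(\psi)\cdot(\psi,\pr\psi)+Q(\psi)(\pr\psi,\pr\psi)+2\Ric(\gb).
\end{equation}
The coefficient $Q$ is bounded. The coefficient $P$, and all derivatives of positive order of $\gb$ and $Q$ in $(t,x)$, are $O(1/r)$.

We prescribe data on a slice $\tau=\tau_0$. They vanish for $v\le0$, so $\psi=0$ for $v\le0$ by finite speed of propagation. We work in the region
\[
\tau_0\le\tau\le-R,\qquad v+|\tau|^{-1/2}\le V .
\]
If $|\psi|\le r^{-2}$, then $\g^{vv}=O(r^{-2})$, while $\g^{-1}(dv,d\tau)\le-c<0$. So the lateral boundary is space-like when $R$ is large, and it is a future boundary. Let $E_N(\tau)$ be the sum of the $L^2$ norms, on the slice $\tau$ of this region, of the space-time derivatives of $\psi$ of order at most $N$. Let $\mathcal F_N(\tau)$ be the same quantity for $\Ric(\gb)$.

\begin{lemma}\label{energy}
As long as $|\psi|\le r^{-2}$ and $\pr^\alpha\psi=O(r^{-2})$ for $|\alpha|\le N/2+1$, we have
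\begin{equation}\label{en}
E_N(\tau)\les\Big(\frac{\tau_0}{\tau}\Big)^{C_N}E_N(\tau_0)+\int_{\tau_0}^\tau\Big(\frac{\tau'}\tau\Big)^{C_N}\mathcal F_N(\tau')\,d\tau' .
\end{equation}
The exponent $C_N$ does not depend on the $S^2$ part of $\gb$.
\end{lemma}

\begin{proof}
Differentiate \eqref{red} up to $N-1$ times and use the multiplier $\nabla\tau$. The flux through the lateral boundary has the favorable sign. The slices are shells of bounded thickness, and $\psi$ vanishes on their inner boundary, so $\|\psi\|_{L^2}\les\|\pr\psi\|_{L^2}$. The deformation tensor of the multiplier, the commutators and the lower order terms all contribute at most
\[
\big(C_N|\tau|^{-1}+O(|\tau|^{-2})\big)
\]
times the energy. The $S^2$ part of $\gb$ and the nonlinear terms enter only through the second, integrable, coefficient. Gronwall's inequality gives \eqref{en}.
\end{proof}

The Sobolev inequalities hold on the slices with uniform constants, and the slices have volume $O(\tau^2)$. Hence $\mathcal F_N\les|\tau|^{1-K}$ whenever $\Ric(\gb)\in S^K$.

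\begin{proof}[Proof of Theorem \ref{scat}]
We work in the flat case, with $V+4$ in place of $V$. Borel summation of the corrections in Lemma \ref{formal} gives a metric $\gb$ such that $\gb-\g_\flat^{(j)}\in S^{j-1}$, and hence $\Ric(\gb)\in S^j$, for every $j$. Solve \eqref{red} with zero Cauchy data at $\tau_0$.

By \eqref{en} with $N=20$ and a continuity argument, the solution exists up to a time $-R$ which is independent of $\tau_0$ and $\ep$. By induction on $N$, all its derivatives decay faster than any power of $|\tau|$, uniformly in $\tau_0$. The derivatives in $\ep$ solve the linearized equations, with sources already controlled, and so obey the same bounds.

Let $\tau_0\to-\infty$ along a subsequence and put $\g_\ep=\gb+\psi$ in the limit. By the Bianchi identity, $H$ solves a homogeneous linear wave equation whose lower order coefficients are $O(1/r)$. It decays faster than any power of $|\tau|$. The estimate \eqref{en} for this equation, with $\tau_0\to-\infty$, gives $H=0$. Thus $\g_\ep$ is a vacuum metric.
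\end{proof}

We record that the construction gives
\begin{equation}\label{tail}
\g_\ep-\g^{(j)}_\flat\in S^{j-1}\qquad\text{for all }j\ge3 .
\end{equation}

\subsection{The constraint equations}
We return to the original scale. Let $\|f\|'_s$ denote the norm of $W^{s-2,4}_{-11/4}$.

\begin{lemma}\label{constr}
There is $\eta_0>0$ with the following property. Suppose that all the norms $\|u\|_s$, $\|f\|'_s$ are finite and that $\|u\|_1+\|f\|_1'\le2\eta_0$. Then there is $w=w(f)$, with all norms $\|w\|_s$ finite and $w(0)=0$, such that $\CC(u+w)=\CC(u)-f$ and
\begin{equation}\label{tame}
\|w\|_s\les\|f\|'_s+\|u\|_s\|f\|'_1,\qquad s=1,\dots,30 .
\end{equation}
If $f_1=f_2$ inside a $2\eta_0$-round surface, then $w(f_1)=w(f_2)$ inside that surface.
\end{lemma}

\begin{proof}
After the invertible substitution $h\mapsto h-(\tr h)e$ in each of the two unknowns, the linearization $\CC_0$ of $\CC$ at the flat data is $(h,\pi)\mapsto(\pr_i\pr_jh^{ij},\pr_i\pi^{ij})$. Following \cite{MT}, let $\chi$ be a smooth function of integral one on $\SSS$, supported in a small cap, and put
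\[
Z^j=\chi\Big(\frac x{|x|}\Big)\frac{x^j}{|x|^3},\qquad K^{ij}=x^iZ^j,\qquad
K^{ij}_l=Z^i\de^j_l+Z^j\de^i_l-\pr_lK^{ij}.
\]
Then $\pr_iK^{ij}=Z^j$, and $\pr_jZ^j$ is the Dirac mass at the origin. Hence these kernels define a right inverse of $\CC_0$. They are homogeneous of degrees $-1$ and $-2$, smooth away from the origin, and supported in a narrow cone.

Split $f$ by a finite partition of unity into a piece supported in $|x|<\frac12$ and pieces supported in narrow sectors. On each sector use a cone which points outward along its axis. This gives a right inverse $\mathcal S$ of $\CC_0$ with the following support property. If $f$ vanishes inside a $2\eta_0$-round surface, then so does $\mathcal Sf$. Indeed, a ray which starts outside such a surface in a nearly radial direction never enters it.

We have $\|\mathcal Sf\|_s\les\|f\|'_s$. Between comparable dyadic annuli this is the Calder\'on-Zygmund estimate. The other interactions are summable because the decay rate $3/4$ lies in $(0,1)$.

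The nonlinear part $\mathcal Q=\CC-\CC_0$ is a sum of terms $a(h)\pr(\pr h,k)$ with $a(0)=0$, and $b(h)(\pr h,k)^2$, where $h=g-e$. Locally $W^{1,4}\subset L^\infty$ and $L^2\subset W^{-1,4}$. So, on a small ball of $\|\cdot\|_1$, the map $\mathcal Q$ is Lipschitz into $\|\cdot\|_1'$ with a small constant. The Gagliardo-Nirenberg inequalities give
\[
\|\mathcal Q(u+w)-\mathcal Q(u)\|'_s\les(\|u\|_1+\|w\|_1)\|w\|_s+\|w\|_1\|u\|_s .
\]
If $\eta_0$ is small, the iteration
\[
w\mapsto-\mathcal S\big(f+\mathcal Q(u+w)-\mathcal Q(u)\big),
\]
started at $w=0$, therefore converges in $\|\cdot\|_1$ and obeys \eqref{tame}. The last assertion of the lemma holds for every iterate, because $\mathcal Q$ is local.

For higher regularity apply the vectorfields $\pr_i$ and $x^i\pr_j$. Their commutators with $\mathcal S$ have the same mapping properties as $\mathcal S$. At each order the highest derivatives of $w$ solve the linearized equation, which is invertible in $\|\cdot\|_1$, with a source controlled by the previous order.
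\end{proof}

\subsection{Proof of Theorem \ref{insert}}
Let $K=C_{20}+100$, where $C_{20}$ is the exponent of Lemma \ref{energy}, enlarged to an integer. In the dilated coordinates put
\[
\gb=\g^{(K+1)}+\big(\g_\ep-\g_\flat^{(K+1)}\big).
\]
By Lemma \ref{formal} and \eqref{tail}, $\Ric(\gb)\in S^K$ uniformly in $\de$. Moreover $\gb\to\g_\ep$ locally smoothly as $\de\to0$.

\medskip
\noindent{\bf The data.} Cut off the $S^2$ part of $\gb-\go$ between $v=V+2$ and $v=V+3$. Undo the dilation, and let $\tilde u$ be the data induced on $\Sigma$. They agree with $u$ outside a shell of thickness $O(\de)$ adjacent to the outer side of $S_p$. Let $\mathcal E=|\nabla v|_g$. Since $dv$ is null, $\mathcal E=\mu_p^{-1/2}$ on $S_p$. The screen is tangent to $\Sigma$, so in the shell
\begin{equation}\label{data}
\tilde g-g=\frac{\ep\de}\varrho F(v/\de,\vt)+O(\de^2),\qquad
\tilde k-k=\pm\frac{\ep\mathcal E}{2\varrho}F'(v/\de,\vt)+O(\de).
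\end{equation}
Each derivative of the remainders costs at most a factor $\de^{-1}$. It follows that
\[
\|\tilde u-u\|_1\les\de^{1/4},\qquad\|\tilde u\|_2\les\de^{-3/4},\qquad\|\tilde u\|_s\les\de^{1-s}.
\]

The Ricci tensor of the truncated metric belongs to $S^2$ in the dilated coordinates. So $f=\CC(\tilde u)$ is $O(1)$ and is supported in the shell. Hence $\|f\|_2'\les\de^{1/4}$. By duality and the trace inequality on the level sets of $v$, also $\|f\|_1'\les\de$. Define
\[
u_\de=\tilde u+w(f).
\]
This is a data set, and \eqref{tame} gives $\|w(f)\|_2\les\de^{1/4}$. In particular $\|u_\de-u\|_1\to0$ and $\|u_\de-\tilde u\|_{cr}\to0$.

We now estimate the cost. The volume element of the shell is $\mathcal E^{-1}\varrho^2\,dv\,d\vt$, and the factor $\varrho^2$ cancels against \eqref{data}. With $\mathcal E_*=\max_{S_p}\mathcal E$ we obtain
\[
\|\tilde u-u\|^2_{\dot H^1\times L^2}\le\de\big(C_F\ep^2\mathcal E_*+o(1)\big),\qquad
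\|\tilde u-u\|^2_{\dot H^2\times\dot H^1}\le\de^{-1}\big(C_F\ep^2\mathcal E_*^3+o(1)\big).
\]
The constant $C_F$ depends only on $F$. This is because $g$ is uniformly close to $e$, and any derivative which does not fall on the variable $v/\de$ gives a term of lower order in $\de$. By interpolation,
\[
\limsup\|\tilde u-u\|_{cr}^2\le C_F\ep^2\mathcal E_*^2=\frac{C_F\ep^2}{\min\mu_p}.
\]
Finally, $\tilde u-u\to0$ in $\dot H^1\times L^2$ and $u\in\dot H^2\times\dot H^1$. So the critical inner product of $u$ with $\tilde u-u$ tends to zero. This proves (i).

\medskip
\noindent{\bf The evolution.} The level sets of $v$ in the shell are $2\eta_0$-round for small $\de$. By Lemma \ref{constr}, $w(f)=0$ inside $S_p$. Let $f_1$ be obtained by cutting off $f$ between $v=(V+1)\de$ and $v=(V+2)\de$. Then $\|f_1\|_s'\les\de^{K-2-s}$. For $v\le(V+1)\de$ we have $w(f)=w(f_1)$, and \eqref{tame} gives $\|w(f_1)\|_{30}\les\de^{K-32}$.

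Dilate again. Choose Cauchy data for $\psi$ on $\Sigma=\{\tau=\tau_0\}$, where $|\tau_0|\approx\de^{-1}$, as follows. The metric $\gb+\psi$ induces $u_\de$ and has the same lapse and shift as $\gb$. The time derivatives of its lapse and shift are fixed by $H=0$. These data vanish for $v\le0$, and $E_{20}(\tau_0)\les\de^{K-40}$.

By \eqref{en} and a continuity argument, the solution of \eqref{red} exists up to a time $-R$ independent of $\de$, and
\begin{equation}\label{small}
E_{20}(\tau)\les|\tau|^{-50}.
\end{equation}
The constraints and the gauge condition hold initially. So $\g=\gb+\psi$, together with the unchanged region $J^-(p)$, is a part of the development of $u_\de$.

As $\de\to0$ the first term on the right of \eqref{en} tends to zero for fixed $\tau$. So does the second, by dominated convergence, because $\Ric(\gb)\to\Ric(\g_\ep)=0$ locally. Thus $\g\to\g_\ep$ in $C^{15}$ on compact subsets of the strip. Complete the slice $\tau=-R'$ of the strip, inside $J^-(p)$, by a space-like cap which converges to the flat one. This proves (ii).

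\medskip
\noindent{\bf The new observer.} We have $\go^{vv}=\go^{vA}=0$ and $\go^{vr}=1$, and the tensor $F/\varrho$ annihilates $\LL$. Together with \eqref{small}, this shows that $\g$ satisfies \eqref{inv} with ten derivatives, uniformly in $\de$. So \eqref{ham} holds uniformly in $\de$.

By (ii) and Cauchy stability there are observers $p_\de$ which converge to $q$. On compact intervals of $s$ their past null geodesics converge to those of $q$, in $C^1$ with respect to $\om$. Beyond any radius $R''$, the quantities $(v,\vt,\xi_v,\xi_A)$ change by $O(1/R'')$ in $C^1$, all the way down to $\Sigma$. These geodesics stay in the region we have constructed, because its lateral boundary is a space-like future boundary.

Consequently, for small $\de$, the map $\om\mapsto\vt$ is a diffeomorphism at every large $r$. The outer part of the cone is then a graph over $(r,\vt)$, on which $v$ and its derivatives in $\vt$ are bounded. The remaining part is $C^1$ close to a compact part of the embedded cone of $q$. Hence $p_\de$ is regular.

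At the original scale, $S_{p_\de}$ is a graph over $S_p$ on which $v=O(\de)$ in $C^1$. So $S_{p_\de}\to S_p$ in $C^1$. On $\Sigma$ we have $\xi=\xi_v\,dv+o(1)$ with $(\xi_v,\vt)\to(\la,\phi)$ uniformly, and the unit normal converges to that of $\go$. Therefore
\[
|\xi(\mathbf n)|\to\la\,\mu_p^{-1/2}\circ\phi\qquad\text{uniformly}.
\]
This proves (iii) and completes the proof of Theorem \ref{insert}. \qed

\end{document}
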